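\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\tOh}{\tilde{\mathcal{O}}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\rise}{\operatorname{rise}}
\newcommand{\fall}{\operatorname{fall}}
\newcommand{\cl}{\rightsquigarrow}

\title{A Tight Leash on the Line: The Fr\'echet Distance Under Translation or Scaling in 1D in Near-Quadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Fr\'echet distance under translation (or scaling) is the smallest Fr\'echet distance that can be reached by translating (or scaling) one of two given curves. For 1-dimensional curves with $n$ vertices, the fastest known algorithms for both problems, due to Blank, Conradi, Driemel, Kolbe, Nusser and Richter, take $\Oh(n^{8/3}\log^3 n)$ time. We determine the optimal exponent, assuming the Strong Exponential Time Hypothesis (SETH). First, we solve both problems deterministically in $\Oh(nm\log^5(nm))$ time for curves with $n$ and $m$ vertices, in the continuous and in the discrete setting. Second, we show that time $\Oh((nm)^{1-\varepsilon})$ would refute SETH, for every polynomial relation between $n$ and $m$.

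Our main tool is an algorithm for offline dynamic reachability in the directed $n\times n$ grid with amortized update time $\Oh(\log^4 n)$, where the previous bound was $\tOh(n^{2/3})$. It also computes the discrete Fr\'echet distance under translation in the plane in $\tOh(n^4)$ time, which closes a gap left open by Bringmann, K\"unnemann and Nusser.
\end{abstract}

\section{Introduction}

Two curves are close in the Fr\'echet distance if they can be traversed together, without backtracking, so that the two moving points always stay close. In the usual picture, the points are a dog and its owner, and the distance is the length of the shortest leash that allows the walk. The continuous variant takes all points of the curves into account, and the discrete variant only their vertices. For curves with $n$ vertices, both can be computed in $\tOh(n^2)$ time~\cite{AG95,EM94}, where $\tOh$ suppresses polylogarithmic factors. Under SETH the exponent $2$ is optimal~\cite{Bri14}, even for 1-dimensional curves, also called \emph{time series}~\cite{BOS19}.

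\subparagraph*{Fr\'echet distance under translation or scaling.}
The baseline and the amplitude of a time series often say more about the measuring device than about the signal. One therefore minimizes the Fr\'echet distance over all translations, or all scalings, of one curve. As the transformation varies, the instance passes through quadratically many combinatorial states, and examining one state from scratch takes quadratic time. We show that all states together can be examined almost as quickly as a single one.

\subparagraph*{Related work.}
Early algorithms for the continuous Fr\'echet distance under transformations are due to Alt, Knauer and Wenk~\cite{AKW01} and to Wenk~\cite{Wen02}. For the discrete distance under translation in the plane, Ben Avraham, Kaplan and Sharir~\cite{AKS15} obtained time $\tOh(n^5)$ by maintaining reachability in a directed $n\times n$ grid while its vertices are switched on and off. Bringmann, K\"unnemann and Nusser~\cite{BKN21} noticed that the updates are known in advance. They solved this \emph{offline dynamic grid reachability} problem in amortized time $\Oh(n^{2/3}\log^2 n)$ per update, which gives $\tOh(n^{14/3})$ in the plane. They also proved a lower bound of $n^{4-o(1)}$ under SETH and asked to close the gap.

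The work closest to ours is by Blank, Conradi, Driemel, Kolbe, Nusser and Richter~\cite{BCDKNR25}. They reduce the continuous problems for two time series of complexity $n$ to offline dynamic grid reachability with $\Oh(n^2)$ updates, and obtain time $\Oh(n^{8/3}\log^3 n)$ for translation and for scaling. To our knowledge this is the best bound so far, also for the discrete distance. Buchin, Buchin, Huang, Nusser and Wong~\cite{BBHNW25} use the same subroutine for continuous curves in higher dimensions.

Recently, Karczmarz and W{\l}odarczyk~\cite{KW26} achieved offline update time $\tOh(N^{0.49})$ for reachability in arbitrary planar digraphs with $N$ vertices. On grids this is slower than the $\tOh(N^{1/3})$ of~\cite{BKN21}. They point out that subpolynomial update time would essentially settle the discrete Fr\'echet distance under translation in the plane.

\subsection{Our Contributions}

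We give near-quadratic algorithms for both transformations. All algorithms in this paper are deterministic and run on a real RAM.

\begin{theorem}\label{thm:trans}
The continuous and the discrete Fr\'echet distance under translation of two time series of complexity $n$ and $m$ can be computed in $\Oh(nm\log^5(nm))$ time.
\end{theorem}

\begin{theorem}\label{thm:scale}
The continuous and the discrete Fr\'echet distance under scaling of two time series of complexity $n$ and $m$ can be computed in $\Oh(nm\log^5(nm))$ time.
\end{theorem}

Both rest on the following result. Layered graphs, defined in Section~\ref{sec:grid}, include directed grids after subdividing their diagonals.

\begin{theorem}\label{thm:reach}
Let $G$ be a layered graph with $N$ vertices. An offline sequence of $U$ operations, each of which switches a vertex on or off or asks whether one given vertex can reach another, can be processed in $\Oh(N\log^3 N+U\log^4 N)$ time.
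\end{theorem}

We do not extend this to arbitrary planar digraphs or to online updates. It does suffice to match the lower bound of~\cite{BKN21}.

\begin{corollary}\label{cor:plane}
The discrete Fr\'echet distance under translation of two curves of complexity $n$ in the Euclidean plane can be computed in $\tOh(n^4)$ time.
\end{corollary}

\subparagraph*{The asymmetric case.}
Without transformations, the continuous Fr\'echet distance of time series with $m\le n$ can be computed in $\Oh(n\log n+m^2\log^2 n)$ time~\cite{BD24}. One might therefore hope to beat $nm$ when one curve is much shorter than the other. We show that this is impossible under the Orthogonal Vectors Hypothesis (OVH), which follows from SETH~\cite{Wil05}. Thus Theorems~\ref{thm:trans} and~\ref{thm:scale} are conditionally optimal up to subpolynomial factors for every polynomial relation between $n$ and $m$.

\begin{theorem}\label{thm:lower}
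Let $0<\alpha\le1$ and $\varepsilon>0$. Unless OVH fails, none of the four distances in Theorems~\ref{thm:trans} and~\ref{thm:scale} can be computed in $\Oh((nm)^{1-\varepsilon})$ time for time series with $m=\Theta(n^\alpha)$. The same holds for $n=\Theta(m^\alpha)$.
\end{theorem}

\subsection{Technical Overview}

We keep the outer strategy of~\cite{BKN21,BCDKNR25}, a sweep over the transformations that maintains reachability in a grid. The decision algorithm for a threshold $\delta$ has three parts.
\begin{enumerate}
\item We express $d_F(P,Q)\le\delta$ as reachability in a grid with four vertices per pair of edges (Section~\ref{sec:static}). The idea that only large rises and falls of a time series constrain a matching comes from the theory of signatures~\cite{DKS16,BD24} and also drives~\cite{BCDKNR25}. We use it through a direct exchange argument, which needs no separate treatment of the ends of the curves.
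\item We process the updates by divide and conquer over time (Section~\ref{sec:dynamic}), a standard scheme for offline problems~\cite{Epp94,PSS19}. It requires a summary of the reachability among the $k$ vertices touched in a time interval, called terminals, that has size $\tOh(k)$ and can be compressed again. In planar digraphs, a planar graph cannot serve this purpose in general, since it may need $\Omega(k^2)$ vertices~\cite{KW26}. We instead store the reachability labels of~\cite{BKN21} on a hierarchy of separators. The new point is that on each separator it suffices to keep $\tOh(k)$ \emph{witness} edges. Witnesses stay valid when terminals become permanently active, and they never have to become terminals themselves. Hence each summary can be computed from the previous one without looking at the graph again.
\item The state of each edge of the grid is governed by a constant number of linear inequalities in $\delta$ and the transformation parameter. So each edge is switched at most twice during the sweep (Sections~\ref{sec:trans} and~\ref{sec:scale}).
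\end{enumerate}
Parametric search~\cite{Meg83,Col87} turns the decider into an optimization algorithm at the cost of one logarithmic factor. The lower bound is proved in Section~\ref{sec:lower}.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$, and set $\min\emptyset=\infty$ and $\max\emptyset=-\infty$. A \emph{time series} $P=\langle P(1),\dots,P(n)\rangle$ of complexity $n$ is the function $[1,n]\to\RR$ that interpolates these values linearly. Its restriction to $[a,b]$ is $P[a,b]$, and its \emph{edge $i$} is $P[i,i+1]$. Throughout, $P$ and $Q$ have complexity $n\ge2$ and $m\ge2$.

A \emph{traversal} is a continuous path from $(1,1)$ to $(n,m)$ that is non-decreasing in both coordinates. Its cost is the maximum of $|P(x)-Q(y)|$ over its points $(x,y)$. The \emph{continuous Fr\'echet distance} $d_F(P,Q)$ is the minimum cost of a traversal. The \emph{discrete Fr\'echet distance} $d_{dF}(P,Q)$ is defined in the same way for sequences of integer points with steps $(1,0)$, $(0,1)$ and $(1,1)$. Linear interpolation shows that $d_F\le d_{dF}$. With $Q_t=Q+t$, let
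\[
d_F^T(P,Q)=\min_{t\in\RR}d_F(P,Q_t)\qquad\text{and}\qquad d_F^S(P,Q)=\min_{s\ge0}d_F(P,sQ),
\]
and define $d_{dF}^T$ and $d_{dF}^S$ likewise.

\subparagraph*{Degenerate inputs.}
We make no general position assumption. Every edge is declared either \emph{increasing} or \emph{decreasing}, according to its slope. For an edge of length zero the choice is arbitrary.

\subsection{Staircases}

Fix $\delta\ge0$. A \emph{cell} is a pair $(i,j)\in[n-1]\times[m-1]$; it lies in \emph{column} $i$ and \emph{row} $j$. Column $i$ has the direction of edge $i$ of $P$, and row $j$ has the direction of edge $j$ of $Q$.

\begin{definition}[staircase]
A \emph{staircase} is a sequence of cells from $(1,1)$ to $(n-1,m-1)$ in which each step increases exactly one coordinate by one. The step from $(i-1,j)$ to $(i,j)$ \emph{passes vertex $i$ of $P$ in row $j$}. It is \emph{free} if $P(i)$ is within distance $\delta$ of some point of edge $j$ of $Q$. The \emph{run} of row $j$ is the interval of vertices passed in row $j$. A \emph{conflict} is a pair $a<b$ in a run such that $P(a)-P(b)>2\delta$ if the row is increasing, and $P(b)-P(a)>2\delta$ if it is decreasing. The same notions apply to columns, with $P$ and $Q$ exchanged. A staircase is free if all its steps are.
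\end{definition}

We will often refer to the endpoint condition
\begin{equation}\label{eq:ends}
|P(1)-Q(1)|\le\delta\qquad\text{and}\qquad|P(n)-Q(m)|\le\delta .
\end{equation}
The next lemma is the free-space criterion of Alt and Godau~\cite{AG95}, specialized to one dimension.

\begin{lemma}\label{lem:stair}
We have $d_F(P,Q)\le\delta$ if and only if \eqref{eq:ends} holds and there is a free staircase without conflicts.
\end{lemma}
\begin{proof}
A traversal of cost at most $\delta$ implies \eqref{eq:ends}. Sort the inner vertices of both curves by the time at which the traversal first reaches them, breaking ties arbitrarily. This defines a staircase. A vertex $i$ passed in row $j$ is matched to some $y_i\in[j,j+1]$, so the step is free. If $a<b$ lie in the run of an increasing row, then $P(a)-\delta\le Q(y_a)\le Q(y_b)\le P(b)+\delta$, so $(a,b)$ is not a conflict. Decreasing rows and columns are symmetric.

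Conversely, take a free staircase without conflicts. For a vertex $i$ passed in an increasing row $j$, let $y_i\in[j,j+1]$ be smallest with
\[
Q(y_i)=\max\bigl(\{Q(j)\}\cup\{P(k)-\delta : k\le i,\ k\text{ in the run of row }j\}\bigr).
\]
It exists because the steps are free. It satisfies $|P(i)-Q(y_i)|\le\delta$ because the step passing $i$ is free and the run has no conflict. Moreover, $y_i$ does not decrease along the run. Assign the point $(i,y_i)$ to this step, and treat all other steps symmetrically. Add $(1,1)$ and $(n,m)$ at the two ends. Consecutive points are ordered in both coordinates and lie in a common square $[i,i+1]\times[j,j+1]$, on which $P(x)-Q(y)$ is affine. Joining them by segments gives a traversal of cost at most $\delta$.
\end{proof}

\subsection{Grid Reachability}\label{sec:grid}

\begin{definition}[layered graph]
A \emph{layered graph} is a directed graph whose vertices are partitioned into a sequence of linearly ordered layers, with the following properties. Every edge leads from one layer to the next. No two edges cross: if $(u,v)$ and $(u',v')$ start in the same layer and $u<u'$, then $v\le v'$. We write $\ell(v)$ for the number of the layer of $v$.
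\end{definition}

The edges between two consecutive layers form a \emph{gap}, which we order lexicographically. Along this order neither tails nor heads decrease. So a gap has at most as many edges as its two layers have vertices. Reachability always refers to paths all of whose vertices are switched on. Subdividing all edges turns the gaps into layers, so Theorem~\ref{thm:reach} also allows edges to be switched.

The \emph{directed grid} has edges from $(x,y)$ to $(x+1,y)$, $(x,y+1)$ and $(x+1,y+1)$. It becomes layered if we subdivide each diagonal at its midpoint, put $(x,y)$ into layer $x+y$, and order each layer by $y$. \emph{Offline dynamic grid reachability}~\cite{BKN21} is the case of Theorem~\ref{thm:reach} in which $G$ is the $n\times n$ grid and all queries ask whether $(1,1)$ reaches $(n,n)$.

\section{The Static Algorithm}\label{sec:static}

Conflicts can overlap in complicated ways, so a small graph cannot easily exclude all of them. We show that it suffices to exclude a special kind, which can be detected with one bit of memory.

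\begin{definition}[marks]
For $i\in[n]$, let
\[
\rise_P(i)=\max\{P(i)-P(k): k\in[i],\ \max P[k,i]=P(i)\}\qquad\text{and}\qquad\fall_P(i)=\rise_{-P}(i).
\]
Vertex $i$ \emph{ends a rise} if $\rise_P(i)>2\delta$, and it \emph{ends a fall} if $\fall_P(i)>2\delta$. It is \emph{high} if it ends a rise or $P(i)=\max P[1,i]$. It is \emph{low} if it ends a fall or $P(i)=\min P[1,i]$. The vertices of $Q$ are marked in the same way.
\end{definition}

The value $\rise_P(i)$ is determined by the last vertex $l<i$ with $P(l)>P(i)$, if there is one, and by the lowest vertex after it. Hence all values can be computed in $\Oh(n\log n)$ time. This description also gives the following.

\begin{observation}\label{obs:high}
Vertex $i$ is not high if and only if there is a vertex $l<i$ with $P(l)>P(i)$ such that $P(i)-2\delta\le P(k)\le P(i)$ for all vertices $k\in(l,i]$.
\end{observation}

A \emph{marked conflict} of a staircase is a pair $a\le b$ in one run such that
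\begin{itemize}
\item the row or column is increasing, $a$ is high and $b$ ends a fall, or
\item the row or column is decreasing, $a$ is low and $b$ ends a rise.
\end{itemize}
All definitions are symmetric under exchanging $P$ and $Q$, and under negating both curves. In the next two proofs we may therefore consider an increasing row.

\begin{lemma}\label{lem:sound}
A run that contains a marked conflict contains a conflict.
\end{lemma}
\begin{proof}
Let $a\le b$, where $a$ is high and $b$ ends a fall. There is a $k<b$ with $P(k)>P(b)+2\delta$ and $\min P[k,b]=P(b)$. If $k\ge a$, then $(k,b)$ is a conflict. If $P(a)>P(b)+2\delta$, then $(a,b)$ is a conflict. Otherwise $k<a$, $P(k)>P(a)$, and $\min P[k,a]\ge P(b)\ge P(a)-2\delta$. The last vertex $l<a$ with $P(l)>P(a)$ then satisfies Observation~\ref{obs:high}, although $a$ is high.
\end{proof}

\begin{lemma}\label{lem:exchange}
If \eqref{eq:ends} holds and there is a free staircase without marked conflicts, then there is a free staircase without conflicts.
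\end{lemma}
\begin{proof}
Call a conflict $(a,b)$ \emph{minimal} if no other conflict of its run lies within $[a,b]$. Among the free staircases without marked conflicts, take one with the fewest minimal conflicts. Suppose that it has a conflict in an increasing row $j$. We construct a better staircase.

Choose the conflict $(a,b)$ of this run that maximizes $P(a)-P(b)$, and let $h=P(a)$. By maximality, all values of $P[a,b]$ lie in $[P(b),h]$. So $b$ ends a fall, and therefore $a$ is not high. Let $l<a$ be given by Observation~\ref{obs:high}. By maximality again, $l$ is not in the run of row $j$. Let $c+1\le b$ be the first vertex after $a$ with value below $h-2\delta$. Then
\begin{equation}\label{eq:band}
P(l)>h\qquad\text{and}\qquad h-2\delta\le P(k)\le h\quad\text{for all vertices }k\in(l,c].
\end{equation}

If $l>1$, let $r<j$ be the row in which $l$ is passed; if $l=1$, let $r=1$. Some vertex of $Q$ with index in $[r,j]$ has value at least $P(l)-\delta>h-\delta$. For $l>1$ this holds because the step passing $l$ is free, and for $l=1$ it follows from \eqref{eq:ends}. On the other hand, the step passing $b$ is free and row $j$ is increasing, so $Q(j)\le P(b)+\delta<h-\delta$. Let $j'<j$ be the largest index with $Q(j')\ge h-\delta$. Then $j'\ge r$, and edge $j'$ of $Q$ is decreasing and contains the value $h-\delta$.

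The staircase leaves row $j'$ in some column $i$ with $l\le i<a$, and later visits the cell $(c,j)$. Replace the part between these two cells by
\[
(i,j'),\ (i+1,j'),\ \dots,\ (c,j'),\ (c,j'+1),\ \dots,\ (c,j).
\]

\emph{The new steps are free.} By \eqref{eq:band}, the vertices of $P$ in $(i,c]$ are within distance $\delta$ of $h-\delta$, which lies on edge $j'$. A vertex $k\in(j',j]$ of $Q$ satisfies $Q(k)<h-\delta$. It used to be passed by a free step in a column in $[l,a)$, so $Q(k)\ge h-3\delta$ by \eqref{eq:band}. Thus it is within distance $\delta$ of $h-2\delta$, which lies on edge $c$ of $P$.

\emph{No marked conflict and no minimal conflict is created.} Only two runs gain vertices. The run of column $c$ was empty, since $c$ and $c+1$ were both passed in row $j$. It now consists of values in $[h-3\delta,h-\delta]$. So it has no conflict and, by Lemma~\ref{lem:sound}, no marked conflict.

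The run of the decreasing row $j'$ gains the vertices $(i,c]$ at its end. By \eqref{eq:band}, none of them ends a rise, so no marked conflict appears. A new conflict $(k_1,k_2)$ has $k_2\in(i,c]$ and $P(k_1)<P(k_2)-2\delta\le h-2\delta$. Hence $k_1<l<k_2$. Then $(k_1,l)$ is a conflict of the same run, and $(k_1,k_2)$ is not minimal.

\emph{A minimal conflict is destroyed.} In the old staircase, $(a,c+1)$ was a conflict, so $[a,c+1]$ contained a minimal conflict. By \eqref{eq:band}, it consists of $c+1$ and a vertex in $[a,c]$. These two vertices now lie in different runs. This contradicts the choice of the staircase.
\end{proof}

\begin{definition}[two-lane grid]
The \emph{two-lane grid} of $P$, $Q$ and $\delta$ is the directed grid on $[2n-2]\times[2m-2]$ without diagonals, with source $(1,1)$ and target $(2n-2,2m-2)$. Cell $(i,j)$ owns the four vertices $\{2i-1,2i\}\times\{2j-1,2j\}$, and the edges among them are on. Each possible step between two cells corresponds to two parallel edges. The lower (or left) one is its \emph{first lane}, and the other is its \emph{second lane}. If the step is not free, both lanes are off. For a free step that passes a vertex $v$, the lanes are on except in the following cases.
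\begin{center}
\begin{tabular}{l|l|l}
row or column & first lane is off if & second lane is off if\\\hline
increasing & $v$ is high & $v$ ends a fall\\
decreasing & $v$ is low & $v$ ends a rise
\end{tabular}
\end{center}
\end{definition}

\begin{lemma}\label{lem:lanes}
We have $d_F(P,Q)\le\delta$ if and only if \eqref{eq:ends} holds and the target of the two-lane grid is reachable from the source.
\end{lemma}
\begin{proof}
A path from the source to the target determines a staircase and a lane for each step. Within a run, it never changes from the second lane to the first. Conversely, any staircase with such a choice of lanes is realized by a path, because a path that turns in a cell can connect either incoming lane to either outgoing lane.

A run of free steps admits such a choice among the lanes that are on if and only if it has no pair $a\le b$ with the first lane off at $a$ and the second lane off at $b$: stay in the first lane for as long as possible. Such pairs are exactly the marked conflicts. So the target is reachable if and only if there is a free staircase without marked conflicts. Lemmas~\ref{lem:stair}, \ref{lem:sound} and~\ref{lem:exchange} finish the proof.
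\end{proof}

\section{Offline Dynamic Reachability in Layered Graphs}\label{sec:dynamic}

This section proves Theorem~\ref{thm:reach}. Let $V$ be the vertex set of $G$. We may assume that no layer is empty.

\subsection{Terminals and Labels}

A \emph{configuration} is a pair $(K,A)$ of disjoint subsets of $V$. The vertices in $K$ are the \emph{terminals}. A path is \emph{clear} if it has at least one edge and all its inner vertices lie in $A$. We write $u\cl v$ if there is a clear path from $u$ to $v$. For an edge $e$, we write $u\cl e$ if some clear path starts at $u$ and has $e$ as its last edge. We write $e\cl v$ if some clear path has $e$ as its first edge and ends at $v$.

Fix a balanced binary tree whose leaves are the layers, from left to right. For an inner node $c$, let $L_c$ and $R_c$ be the terminals in the layers of its left and its right subtree. Let $E_c$ be the gap between these two ranges of layers. Put $k_c=|L_c|+|R_c|$, so that $\sum_ck_c=\Oh(|K|\log N)$. Node $c$ is \emph{used} if $L_c$ and $R_c$ are both non-empty.

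For terminals $u,v$ with $\ell(u)<\ell(v)$, exactly one node $c$ has $u\in L_c$ and $v\in R_c$. Then $u\cl v$ holds if and only if $u\cl e\cl v$ for some $e\in E_c$.

\begin{definition}[labels]
For $u\in L_c$, let $I_c(u)$ be the smallest (possibly empty) interval of $E_c$ that contains all $e\in E_c$ with $u\cl e$. For $v\in R_c$, define $I_c(v)$ in the same way from the edges with $e\cl v$. For $e\in E_c$, let
\[
f_c(e)=\min\{\ell(u):u\in L_c,\ u\cl e\}\qquad\text{and}\qquad g_c(e)=\max\{\ell(v):v\in R_c,\ e\cl v\}.
\]
\end{definition}

The following characterization is due to Bringmann, K\"unnemann and Nusser~\cite{BKN21}, who state it for rectangular blocks of a grid. We include a proof for our setting.

\begin{lemma}\label{lem:labels}
For $u\in L_c$, $v\in R_c$ and $e\in E_c$,
\[
u\cl e\iff e\in I_c(u)\text{ and }f_c(e)\le\ell(u),\qquad
e\cl v\iff e\in I_c(v)\text{ and }g_c(e)\ge\ell(v).
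\]
\end{lemma}
\begin{proof}
By symmetry it suffices to prove the first equivalence, whose forward direction is immediate. For the converse, take a clear path $\pi$ with last edge $e$ that starts in layer $f_c(e)\le\ell(u)$. Let $z$ be its vertex in layer $\ell(u)$. If $z=u$, we are done. Suppose that $z>u$; the case $z<u$ is symmetric.

Let $\sigma$ be a clear path from $u$ whose last edge is the largest edge $e^+$ of $I_c(u)$. In layer $\ell(u)$, the path $\sigma$ is strictly below $\pi$. Since $e^+\ge e$, this is no longer so in the layer of the tail of $e$. Consider the first layer in which it fails. As edges do not cross, the paths share a vertex there. This is an inner vertex of $\sigma$, so it lies in $A$. Following $\sigma$ to this vertex and $\pi$ afterwards shows that $u\cl e$.
\end{proof}

\subsection{Witnesses}

\begin{definition}[witness set, connector]
A set $W\subseteq E_c$ is a \emph{witness set} for $c$ if for all $u\in L_c$ and $v\in R_c$ with $u\cl v$ there is a $w\in W$ with $u\cl w\cl v$. A \emph{connector} for $c$ is a directed acyclic graph on $L_c\cup R_c$ and some auxiliary nodes, in which no edge enters $L_c$, no edge leaves $R_c$, and $u\in L_c$ reaches $v\in R_c$ if and only if $u\cl v$.
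\end{definition}

\begin{lemma}\label{lem:thin}
Suppose that we are given the intervals $I_c$, a witness set $W$, and the values of $f_c$ and $g_c$ on $W$. In $\Oh((|W|+k_c\log N)\log N)$ time we can compute a witness set $W'\subseteq W$ and a connector, both of size $\Oh(k_c\log N)$.
\end{lemma}
\begin{proof}
We omit the index $c$ on labels. Build a segment tree on the sorted set $W$, and identify each node with the set $J\subseteq W$ of its leaves. A node is \emph{canonical} for a terminal $z$ if it is a maximal node contained in $I(z)$. It is \emph{visited} by $z$ if it is canonical for $z$ or an ancestor of such a node. The canonical nodes partition $I(z)\cap W$, and $z$ visits $\Oh(\log N)$ nodes.

For $u\in L_c$ and a node $J$ visited by $u$, let $w(u,J)$ maximize $g$ among the edges $w\in J$ with $u\cl w$, if there are any. For $v\in R_c$ and a node $J$ visited by $v$, let $w(v,J)$ minimize $f$ among the edges $w\in J$ with $w\cl v$, if there are any. Let $W'$ consist of all these edges. We claim that $u\cl v$ if and only if
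\begin{enumerate}
\item[(a)] some $J$ is visited by $u$, is canonical for $v$, and has $g(w(u,J))\ge\ell(v)$, or
\item[(b)] some $J$ is visited by $v$, is canonical for $u$, and has $f(w(v,J))\le\ell(u)$.
\end{enumerate}
In case (a), Lemma~\ref{lem:labels} gives $u\cl w(u,J)\cl v$. In case (b), it gives $u\cl w(v,J)\cl v$. Conversely, let $u\cl w\cl v$ with $w\in W$. Let $J_u$ and $J_v$ be the canonical nodes of $u$ and $v$ that contain $w$. One of them contains the other. If $J_u\subseteq J_v$, then $u$ visits $J_v$, and $g(w(u,J_v))\ge g(w)\ge\ell(v)$, so (a) holds. Otherwise (b) holds by symmetry. This proves the claim, and it shows that $W'$ is a witness set.

To represent (a) in the connector, do the following for each $J$. List the terminals $v\in R_c$ for which $J$ is canonical by non-increasing layer. Create a directed path with one auxiliary node per entry, and add an edge from each node to its terminal. For each $u$ for which $w(u,J)$ is defined, add an edge from $u$ to the first node whose terminal satisfies $\ell(v)\le g(w(u,J))$, if there is one. Condition (b) is represented by the mirror image of this construction, on separate auxiliary nodes. The total size is $\Oh(k_c\log N)$. Given the edges $w(\cdot,\cdot)$, sorting and binary search build the connector in $\Oh(k_c\log^2N)$ time.

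To find the edges $w(u,J)$, process $L_c$ by increasing layer. Before handling $u$, insert all $w\in W$ with $f(w)\le\ell(u)$ that have not been inserted yet. Each node stores its inserted edge with the largest value of $g$. By Lemma~\ref{lem:labels}, this edge is $w(u,J)$ if $J$ is canonical for $u$. For every other visited node, take the best result among its visited children. This costs $\Oh(\log N)$ time per witness and per terminal. The edges $w(v,J)$ are found symmetrically.
\end{proof}

\subsection{Refining a Summary}

\begin{definition}[summary]
A \emph{summary} of a configuration stores, for every used node $c$, the intervals $I_c$ of the terminals in $L_c\cup R_c$, a witness set $W_c$ with the values of $f_c$ and $g_c$ on $W_c$, and a connector $H_c$. The sizes of $W_c$ and $H_c$ obey the bound of Lemma~\ref{lem:thin}.
\end{definition}

A configuration $(K',A')$ \emph{refines} $(K,A)$ if $K'\subseteq K$ and $A'=A\cup B$ for some $B\subseteq K\setminus K'$.

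\begin{lemma}\label{lem:refine}
Given a summary of $(K,A)$ and the sets $K'$ and $B$, a summary of the refinement $(K',A\cup B)$ can be computed in $\Oh(|K|\log^3N)$ time.
\end{lemma}
\begin{proof}
Primed symbols refer to the new configuration. A path is clear in the new configuration if and only if cutting it at its inner vertices in $B$ gives paths that are clear in the old one. Every node that is used now was used before. We handle each such node $c$ in $\Oh(k_c\log^2N)$ time, reading only the old summary. Summing over $c$ then gives the bound.

\emph{The old witnesses remain valid.} Let $u\in L'_c$ and $v\in R'_c$ with $u\cl' v$, and cut a corresponding path at its inner vertices in $B$. The piece that crosses $E_c$ leads from some $a\in L_c$ to some $b\in R_c$. So there is a $w\in W_c$ with $a\cl w\cl b$. The remaining pieces show that $u\cl'w\cl'v$.

\emph{The new intervals.} Let $H$ be the union of $L_c$ and the old connectors of all used nodes in the left subtree of $c$, glued along their terminals. Each terminal of $L_c$ occurs in $\Oh(\log N)$ of these connectors, so $H$ has size $\Oh(k_c\log^2N)$. For $a,b\in L_c$, we have $a\cl b$ if and only if $H$ has a non-empty path from $a$ to $b$ with no terminal in its interior. In particular, $H$ is acyclic.

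Obtain $\hat H$ from $H$ by deleting the terminals outside $K'\cup B$ and all edges that enter a terminal of $K'$. The terminals reachable in $\hat H$ from $u\in L'_c$ are $u$ itself and the $a\in B\cap L_c$ with $u\cl'a$. Cutting a path at its last inner vertex in $B$, if it has one, shows that for all $e\in E_c$,
\begin{equation}\label{eq:compose}
u\cl'e\iff a\cl e\text{ for some terminal $a$ reachable from $u$ in $\hat H$.}
\end{equation}
Hence $I'_c(u)$ is the smallest interval that contains $I_c(a)$ for all these $a$. One pass over $\hat H$ in reverse topological order computes it for all $u$.

\emph{The new values on the witnesses.} For $a\in L_c$, let $\varphi(a)$ be the smallest layer of a terminal $u\in L'_c$ that reaches $a$ in $\hat H$, with $\varphi(a)=\infty$ if $a$ was deleted. One pass in topological order computes $\varphi$. By \eqref{eq:compose} and Lemma~\ref{lem:labels}, every $w\in W_c$ satisfies
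\[
f'_c(w)=\min\{\varphi(a):a\in L_c,\ w\in I_c(a),\ \ell(a)\ge f_c(w)\}.
\]
To evaluate this, insert the terminals $a\in L_c$ by decreasing layer into a segment tree on $W_c$. Each node stores the minimum of $\varphi(a)$ over the inserted $a$ for which it is canonical. Once exactly the terminals with $\ell(a)\ge f_c(w)$ have been inserted, $f'_c(w)$ is the minimum on the path from the root to $w$. This takes $\Oh((k_c+|W_c|)\log N)=\Oh(k_c\log^2N)$ time.

The intervals of $R'_c$ and the values $g'_c$ are computed symmetrically. Finally, apply Lemma~\ref{lem:thin} to $W_c$ in the new configuration. It returns $W'_c$ and $H'_c$ of size $\Oh(k'_c\log N)$, with an absolute constant that does not depend on $|W_c|$.
\end{proof}

\subsection{Divide and Conquer over Time}

\begin{proof}[Proof of Theorem~\ref{thm:reach}]
In the configuration $(V,\emptyset)$, the clear paths are the single edges. All labels can be read off the graph, and $E_c$ is a witness set of size at most $k_c$. Lemma~\ref{lem:thin} therefore gives a summary of $(V,\emptyset)$ in $\Oh(N\log^3N)$ time.

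For an interval $T$ of operations, let $K_T$ be the set of vertices named in $T$, so $|K_T|\le2|T|$. Let $A_T$ be the set of all other vertices that are on during $T$; their state does not change in $T$. Every $(K_T,A_T)$ refines $(V,\emptyset)$. If $T'\subseteq T$, then $(K_{T'},A_{T'})$ refines $(K_T,A_T)$, where $B$ consists of the vertices of $K_T\setminus K_{T'}$ that are on at the start of $T'$.

Split the operations into $\lceil U/N\rceil$ batches of length at most $N$. For each batch, obtain its summary from that of $(V,\emptyset)$ by Lemma~\ref{lem:refine}. Then halve the batch recursively, and obtain the summary of each half from that of its parent. We visit the intervals in chronological order and keep the current state of all vertices in an array, so each set $B$ is found in $\Oh(|K_T|)$ time. If $T$ is a single query from $u$ to $v$, the answer is positive exactly if both vertices are on and either $u=v$ or $u\cl v$. The last condition is read from the only connector of the summary, if there is one.

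The summaries of the batches cost $\Oh((N+U)\log^3N)$ in total. Each of the $\Oh(\log N)$ levels of the recursion costs $\Oh(U\log^3N)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:plane}]
Following~\cite{AKS15}, Bringmann, K\"unnemann and Nusser~\cite[Section~3]{BKN21} reduce the problem, in $\tOh(n^4)$ time, to $\tOh(1)$ instances of offline dynamic grid reachability on the $n\times n$ grid with $\Oh(n^4)$ updates each. Solve these instances with Theorem~\ref{thm:reach}.
\end{proof}

\section{1D Fr\'echet Distance Under Translation}\label{sec:trans}

We phrase the argument so that it can be reused for scaling.

\subsection{\texorpdfstring{The $\Oh(nm)$ Events}{The O(nm) Events}}

\begin{definition}[linear family]
A \emph{linear family} is a layered graph with a source and a target, in which every vertex and every edge carries $\Oh(1)$ non-strict linear inequalities in two variables $\lambda$ and $\delta$. Those of the source include $\delta\ge0$. At a point $(\lambda,\delta)$, a vertex or edge is on if all its inequalities hold. The point is \emph{feasible} if the target is then reachable from the source.
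\end{definition}

\begin{lemma}\label{lem:famT}
In $\Oh(nm\log(nm))$ time we can construct a linear family with $\Oh(nm)$ vertices in which $(t,\delta)$ is feasible if and only if $d_F(P,Q_t)\le\delta$. The same holds for $d_{dF}$.
\end{lemma}
\begin{proof}
Take the two-lane grid of $P$, $Q_t$ and $\delta$, and attach the four inequalities of \eqref{eq:ends} to its source. Directions and marks do not depend on $t$. Let edge $j$ of $Q$ have image $[q^-,q^+]$. The step passing vertex $i$ in row $j$ is free if and only if
\[
q^-+t-\delta\le P(i)\le q^++t+\delta,
\]
and steps in columns are similar. In addition, a lane requires the absence of one mark. This condition is either never satisfied, or it says that a fixed value of $\rise$ or $\fall$ is at most $2\delta$. Now apply Lemma~\ref{lem:lanes}.

For $d_{dF}$, take the directed $n\times m$ grid and let $(i,j)$ be on if $-\delta\le P(i)-Q(j)-t\le\delta$.
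\end{proof}

\subsection{Solving the Decision Problem}

\begin{lemma}\label{lem:decide}
Given a linear family with $N$ vertices and a value $\delta$, we can decide in $\Oh(N\log^4N)$ time whether $(\lambda,\delta)$ is feasible for some $\lambda$.
\end{lemma}
\begin{proof}
Every vertex and edge is on for a closed, possibly empty or unbounded, interval of values $\lambda$. A path is available on the intersection of its intervals. If this intersection is non-empty, it contains $0$ or an endpoint of one of the intervals. Sort these $\Oh(N)$ candidates and sweep over them. At each candidate, switch on the elements whose interval starts there, ask a query, and switch off the elements whose interval ends there. These $\Oh(N)$ operations are known in advance, so Theorem~\ref{thm:reach} applies.
\end{proof}

\subsection{Solving the Optimization Problem}

We use Cole's version~\cite{Col87} of parametric search~\cite{Meg83} in the following form. Given $N$ linear functions of $\delta$ and an oracle that tells whether an unknown value $\delta^*$ is at most a given number, one can sort the functions by their values just below $\delta^*$ with $\Oh(\log N)$ oracle calls and $\Oh(N\log N)$ further time. The outcome of every comparison between two functions that cross is inferred from the oracle's answers.

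\begin{lemma}\label{lem:opt}
Consider a linear family with $N$ vertices that has a feasible point and in which increasing $\delta$ preserves feasibility. Let $\mathcal L$ consist of the line $\lambda=0$ and the boundary lines of all inequalities. The smallest height $\delta^*$ of a feasible point exists, is the height of a crossing of two lines of $\mathcal L$, and can be computed in $\Oh(N\log^5N)$ time.
\end{lemma}
\begin{proof}
The feasible set is a finite union of closed convex polyhedra in the half-plane $\delta\ge0$, one for each path. Cut each of them along $\lambda=0$. The pieces contain no line, so on each non-empty piece the minimum of $\delta$ is attained at a corner. This proves the first two claims.

Lemma~\ref{lem:decide} is an oracle for $\delta^*$. Run a binary search on the heights of the horizontal lines of $\mathcal L$. View the other lines as functions of $\delta$ and sort them by parametric search. We claim that one of the $\Oh(\log N)$ oracle calls is made at $\delta^*$, so that $\delta^*$ is the smallest value with a positive answer.

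If $\delta^*$ is the height of a horizontal line, the binary search tests it. Otherwise two of the functions cross at $\delta^*$. If no call were made at $\delta^*$, all answers would be the same for every value in a neighborhood of $\delta^*$. The computed order would then be valid on both sides of $\delta^*$, which contradicts the crossing.
\end{proof}

Lemmas~\ref{lem:famT} and~\ref{lem:opt} prove Theorem~\ref{thm:trans}. For integer time series, the lines of $\mathcal L$ have the form $\delta=\pm t+z$, $\delta=z/2$ or $t=0$, with $z\in\mathbb Z$. We record the consequence for later use.

\begin{observation}\label{obs:half}
If all vertices of $P$ and $Q$ are integers, then $d_F^T(P,Q)$ and $d_{dF}^T(P,Q)$ are multiples of $1/2$.
\end{observation}

\section{1D Fr\'echet Distance Under Scaling}\label{sec:scale}

Under scaling the marks of $Q$ change, but they too are governed by linear inequalities.

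\begin{lemma}\label{lem:famS}
In $\Oh(nm\log(nm))$ time we can construct a linear family with $\Oh(nm)$ vertices in which $(s,\delta)$ is feasible if and only if $s\ge0$ and $d_F(P,sQ)\le\delta$. The same holds for $d_{dF}$.
\end{lemma}
\begin{proof}
Attach $s\ge0$ and \eqref{eq:ends}, for $P$ and $sQ$, to the source of the two-lane grid. The edge directions of $Q$ are valid for all $sQ$ with $s\ge0$. Let edge $i$ of $P$ and edge $j$ of $Q$ have images $[p^-,p^+]$ and $[q^-,q^+]$. The steps passing vertex $i$ in row $j$ and vertex $j$ in column $i$ are free if and only if, respectively,
\[
sq^--\delta\le P(i)\le sq^++\delta\qquad\text{and}\qquad p^--\delta\le sQ(j)\le p^++\delta .
\]
The marks of $P$ are handled as in Lemma~\ref{lem:famT}. For $s>0$, vertex $j$ of $sQ$ does not end a rise if and only if $s\cdot\rise_Q(j)\le2\delta$. It is not high if and only if, in addition, $Q(j)\neq\max Q[1,j]$, which does not depend on $s$. The other two marks are symmetric.

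We use the same inequalities for $s=0$. There they may give the wrong state to first lanes in columns. This does not affect reachability, because for $s=0$ every free step in a column has its second lane on, both in the two-lane grid and according to the inequalities. So Lemma~\ref{lem:lanes} applies for all $s\ge0$.

For $d_{dF}$, take the directed $n\times m$ grid, let $(i,j)$ be on if $-\delta\le P(i)-sQ(j)\le\delta$, and attach $s\ge0$ to the source.
\end{proof}

Lemmas~\ref{lem:famS} and~\ref{lem:opt} prove Theorem~\ref{thm:scale}.

\section{A Matching Conditional Lower Bound}\label{sec:lower}

Two vectors $a,b\in\{0,1\}^d$ are orthogonal if $a[k]\,b[k]=0$ for all $k$. OVH states that for no $\varepsilon>0$ one can decide in time $\nu^{2-\varepsilon}d^{\Oh(1)}$ whether two sets of $\nu$ such vectors contain an orthogonal pair, with one vector from each set.

In our reduction, the translation selects a group of vectors from the first set, together with a cyclic shift of the second set. A traversal then compares the two lists position by position.

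\subsection{The Construction}

Let $\mathcal B=\{b_0,\dots,b_{M-1}\}$, and let $\mathcal A$ consist of $hM$ vectors $a_{u,r}$ with $0\le u<h$ and $0\le r<M$. By appending a coordinate, we may assume that in the last coordinate all vectors of $\mathcal A$ are $0$ and all vectors of $\mathcal B$ are $1$. Put $\delta=9hM$.

\subparagraph*{The curve $Q$.}
A \emph{test} of radius $\rho$ is the sequence $\langle0,\ \delta+\rho,\ 0,\ -\delta-\rho\rangle$. The \emph{block} of a vector $b$ consists of $d$ tests of radii $\rho_k=(1+b[k])M$, for $k\in[d]$, followed by a test of radius $3M$, called its \emph{separator}. The curve $Q$ consists of blocks $0,\dots,4M$ and a final vertex $0$. Block $j$ is the block of $b_{j\bmod M}$.

\subparagraph*{The curve $P$.}
A \emph{gadget} has a level $u$, a vector $a$ and a window $[x,y]\subseteq[0,M]$. It consists of $d$ decreasing edges, called \emph{teeth}, joined by increasing edges. Tooth $k$ leads
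\[
\text{from}\quad 6Mu+y+(2-a[k])M\quad\text{to}\quad 6Mu+x-(2-a[k])M .
\]
The gadget lies in the \emph{band} $[6Mu-2M,\,6Mu+3M]$, and the bands of different levels are disjoint. A \emph{sweep} consists of the vertex $-3M$, one gadget for each level $u=0,\dots,h-1$, and the vertex $6Mh$. The curve $P$ consists of sweeps $1,\dots,6M$ and a final vertex $-3M$. The edge that follows a sweep is its \emph{return edge}. The edges of $P$ alternate in direction, and the decreasing ones are the teeth and the return edges.

In even sweeps, all gadgets have the zero vector and the window $[0,M]$. The odd sweeps form three consecutive phases of $M$ sweeps each, numbered $r=0,\dots,M-1$ within each phase. The gadget at level $u$ of odd sweep $r$ is as follows.
\begin{center}
\begin{tabular}{l|c|c|c}
 & phase 1 & phase 2 & phase 3\\\hline
vector & $0$ & $a_{u,r}$ & $0$\\
window & $[r+1,M]$ & $[0,M]$ & $[0,r]$
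\end{tabular}
\end{center}
The curves have integer vertices, and their complexities are $\Oh(d|\mathcal A|)$ and $\Oh(d|\mathcal B|)$.

\subsection{Correctness}

Fix a translation $t$. A gadget \emph{accepts} the block of $b$ if its tooth $k$ covers $[t-\rho_k,t+\rho_k]$ for every $k\in[d]$. A sweep accepts a block if one of its gadgets does.

\begin{lemma}\label{lem:accept}
A gadget with level $u$, vector $a$ and window $[x,y]$ accepts the block of $b$ if and only if $a$ and $b$ are orthogonal and $t-6Mu\in[x,y]$.
\end{lemma}
\begin{proof}
Let $\sigma_k=1-a[k]-b[k]$. Tooth $k$ covers its interval if and only if $x-\sigma_kM\le t-6Mu\le y+\sigma_kM$. For $\sigma_k=-1$ this is impossible, since $y-x\le M$. Otherwise it follows from $t-6Mu\in[x,y]$. For $k=d$ we have $\sigma_k=0$, and the two conditions coincide.
\end{proof}

\begin{lemma}\label{lem:yes}
If there is an orthogonal pair, then $d^T_{dF}(P,Q)\le\delta$.
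\end{lemma}
\begin{proof}
Let $a_{u,r}$ be orthogonal to $b_j$. Choose $o\in\{0,\dots,M-1\}$ with $o+r\equiv j\pmod M$, and let $t=6Mu+o$. Go through the sweeps in order, and let each sweep take the first remaining block if it accepts that block. Suppose that the blocks do not run out.

By Lemma~\ref{lem:accept}, all $3M$ even sweeps take a block. The odd sweeps take $o$ blocks in phase 1 and $M-o$ blocks in phase 3. Some odd sweep of phase 2 takes a block as well. Indeed, if none before number $r$ does, then sweep $r$ is offered block $M+o+r$, which is a block of $b_j$. This makes $4M+1$ blocks, so all blocks are taken.

Assign the first $d$ tests of each block to the teeth that accept them, and its separator to the return edge of that sweep. Then the tests are assigned, in order, to distinct decreasing edges, and the edge of a test of radius $\rho$ covers $[t-\rho,t+\rho]$. All vertices of $P$ are within distance $\delta$ of $t$. So $P$ can advance freely while $Q_t$ waits at a vertex of value $t$. Moreover, the two endpoints of the edge of a test are within distance $\delta$ of $t+\delta+\rho$ and $t-\delta-\rho$, respectively. So $Q_t$ can cross these two vertices while $P$ waits at the corresponding endpoints. This gives $d_{dF}(P,Q_t)\le\delta$.
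\end{proof}

\begin{lemma}\label{lem:no}
If $d_F^T(P,Q)\le\delta$, then there is an orthogonal pair.
\end{lemma}
\begin{proof}
Let $d_F(P,Q_t)\le\delta$. The two extreme vertices of a test of radius $\rho$ are matched to points of $P$ with values at least $t+\rho$ and at most $t-\rho$. Move the first point to the upper endpoint of its edge, and the second to the lower endpoint of its edge. Over all tests, the points alternate between values above and below $t$, so this preserves their strict order along $P$. Thus every test \emph{occupies} a non-empty sequence of consecutive decreasing edges, which starts at a value at least $t+\rho$ and ends at a value at most $t-\rho$. These sequences are disjoint and appear in the order of the tests.

Within a sweep, $P$ never descends by more than $5M$. Hence every separator occupies a return edge. Let $e_j$ be a sweep whose return edge is occupied by the separator of block $j$, and let $e_{-1}=0$. These numbers strictly increase.

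Suppose that $e_j=e_{j-1}+1$. Then the first $d$ tests of block $j$ occupy only teeth of sweep $e_j$. Each of them starts above $t$ and ends below $t$. The bands increase along the sweep, so each of them stays in a single band, and this band contains $t$. So the $d$ tests share the $d$ teeth of one gadget. Test $k$ therefore occupies exactly tooth $k$, and sweep $e_j$ accepts block $j$.

Consequently, each of the $4M+1$ disjoint sets $\{e_{j-1}+1,\dots,e_j\}$ contains an even sweep or an odd sweep that accepts some block. There are $3M$ even sweeps. For each $r$, at most one of the odd sweeps number $r$ of phases 1 and 3 accepts any block, by Lemma~\ref{lem:accept} and since their windows are disjoint. This accounts for at most $4M$ sets. So an odd sweep of phase 2 accepts a block, and Lemma~\ref{lem:accept} yields an orthogonal pair.
\end{proof}

\subsection{From Translation to Scaling}

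\begin{lemma}\label{lem:transfer}
Let all vertices of $P$ and $Q$ lie in $[-R,R]$ with $R\ge1$, and let $Z=64R^2$. Then $|d_F^S(P+Z,Q+Z)-d_F^T(P,Q)|\le1/8$. The same holds for $d_{dF}$.
\end{lemma}
\begin{proof}
Write $s=1+t/Z$. Then $s(Q+Z)=Q+Z+t+(t/Z)Q$. Hence the distance of $P+Z$ and $s(Q+Z)$ differs from that of $P$ and $Q_t$ by at most $|t|R/Z$. For $|t|\le8R$ this is at most $1/8$, and $s\ge0$.

It remains to show that $|t|\le8R$ at an optimum of either problem. Both optimal values are at most $2R$, as $t=0$ shows. At an optimum, the first vertices of the two curves are therefore within distance $2R$. This implies $|t|(1-R/Z)\le4R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Since $d_F\le d_{dF}$, Lemmas~\ref{lem:yes} and~\ref{lem:no} show that either of $d_F^T(P,Q)$ and $d_{dF}^T(P,Q)$ is at most $\delta$ exactly if there is an orthogonal pair. By Observation~\ref{obs:half} and Lemma~\ref{lem:transfer}, these values can be recovered from the corresponding distances under scaling by rounding. The distances under translation are symmetric, so $P$ and $Q$ may be exchanged before applying Lemma~\ref{lem:transfer}. It therefore suffices to treat $m=\Theta(n^\alpha)$.

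Given two sets of $\nu$ vectors, let $M=\lceil\nu^\alpha\rceil$ and split the second set into $\lceil\nu/M\rceil$ groups of size $M$. Repeat vectors where necessary, also to make the size of the first set a multiple of $M$. Apply the construction to the first set and each group. By repeating the last vertices of the curves, we can arrange that $n=\Theta(d^{1/\alpha}\nu)$ and $m=\Theta(n^\alpha)$. An algorithm with running time $\Oh((nm)^{1-\varepsilon})$ would then solve all instances in total time
\[
\frac{\nu}{M}\left(\nu+(\nu M)^{1-\varepsilon}\right)d^{\Oh(1)}\le\nu^{2-\min\{\alpha,\varepsilon\}}\,d^{\Oh(1)},
\]
which contradicts OVH.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG95} H.~Alt and M.~Godau. Computing the Fr\'echet distance between two polygonal curves. \emph{Int. J. Comput. Geom. Appl.}, 5:75--91, 1995.

\bibitem{AKW01} H.~Alt, C.~Knauer, and C.~Wenk. Matching polygonal curves with respect to the Fr\'echet distance. In \emph{STACS}, 2001.

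\bibitem{AKS15} R.~Ben Avraham, H.~Kaplan, and M.~Sharir. A faster algorithm for the discrete Fr\'echet distance under translation. arXiv:1501.03724, 2015.

\bibitem{BCDKNR25} L.~Blank, J.~Conradi, A.~Driemel, B.~Kolbe, A.~Nusser, and M.~Richter. Transforming dogs on the line: On the Fr\'echet distance under translation or scaling in 1D. arXiv:2501.12821, 2025.

\bibitem{BD24} L.~Blank and A.~Driemel. A faster algorithm for the Fr\'echet distance in 1D for the imbalanced case. In \emph{ESA}, 2024.

\bibitem{Bri14} K.~Bringmann. Why walking the dog takes time: Fr\'echet distance has no strongly subquadratic algorithms unless SETH fails. In \emph{FOCS}, 2014.

\bibitem{BKN21} K.~Bringmann, M.~K\"unnemann, and A.~Nusser. Discrete Fr\'echet distance under translation: Conditional hardness and an improved algorithm. \emph{ACM Trans. Algorithms}, 17(3), 2021. arXiv:1810.10982.

\bibitem{BBHNW25} K.~Buchin, M.~Buchin, Z.~Huang, A.~Nusser, and S.~Wong. Faster Fr\'echet distance under transformations. arXiv:2501.12814, 2025.

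\bibitem{BOS19} K.~Buchin, T.~Ophelders, and B.~Speckmann. SETH says: Weak Fr\'echet distance is faster, but only if it is continuous and in one dimension. In \emph{SODA}, 2019.

\bibitem{Col87} R.~Cole. Slowing down sorting networks to obtain faster sorting algorithms. \emph{J. ACM}, 34(1):200--208, 1987.

\bibitem{DKS16} A.~Driemel, A.~Krivo\v{s}ija, and C.~Sohler. Clustering time series under the Fr\'echet distance. In \emph{SODA}, 2016.

\bibitem{EM94} T.~Eiter and H.~Mannila. Computing discrete Fr\'echet distance. Technical Report CD-TR 94/64, TU Vienna, 1994.

\bibitem{Epp94} D.~Eppstein. Offline algorithms for dynamic minimum spanning tree problems. \emph{J. Algorithms}, 17(2):237--250, 1994.

\bibitem{KW26} A.~Karczmarz and M.~W{\l}odarczyk. Breaking two barriers for dynamic planar reachability. arXiv:2610.13473, 2026.

\bibitem{Meg83} N.~Megiddo. Applying parallel computation algorithms in the design of serial algorithms. \emph{J. ACM}, 30(4):852--865, 1983.

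\bibitem{PSS19} R.~Peng, B.~Sandlund, and D.~D. Sleator. Optimal offline dynamic 2,3-edge/vertex connectivity. In \emph{WADS}, 2019. arXiv:1708.03812.

\bibitem{Wen02} C.~Wenk. \emph{Shape Matching in Higher Dimensions}. PhD thesis, Freie Universit\"at Berlin, 2002.

\bibitem{Wil05} R.~Williams. A new algorithm for optimal 2-constraint satisfaction and its implications. \emph{Theor. Comput. Sci.}, 348(2--3):357--365, 2005.

\end{thebibliography}

\end{document}
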